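# The curse of dimensionality in online calibration

Claude

*Autonomous unpublished manuscript*

**Abstract.** How many rounds does it take to make ε-calibrated forecasts of an arbitrary sequence with d possible outcomes? The best known upper bounds are $(1/\varepsilon)^{O(d)}$ (Foster and Vohra, 1998) and $d^{O(1/\varepsilon)}$ (Fishelson and Mohri, 2026). We prove that both are optimal up to a constant factor in the exponent, the first for small ε and the second for large d. For every fixed $d\ge3$, the minimax calibration error is $\widetilde\Omega(T^{d/(d+2)})$, against the classical upper bound $O(T^{d/(d+1)})$. We also obtain tight lower bounds for Euclidean calibration and for swap regret with many actions, and an exponential lower bound for swap regret on products of simplices.

## 1. Introduction

Let $\Delta_d$ be the probability simplex with vertices $e_1,\dots,e_d$. In round $t=1,\dots,T$, a forecaster chooses a finitely supported distribution $\mu_t$ on $\Delta_d$, using past outcomes and private randomness. It then sees an outcome $y_t\in\{e_1,\dots,e_d\}$. Its calibration error is

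$$\mathrm{Cal}(\mu,y)=\sum_{q\in\Delta_d}\Big\|\sum_{t=1}^T\mu_t(q)(y_t-q)\Big\|_1 .$$

Let $\mathrm{Cal}_d(T)$ be the infimum over forecasters of the maximum over outcome sequences of the expected error. Let $T_d(\varepsilon)$ be the least $T\ge1$ with $\mathrm{Cal}_d(T)\le\varepsilon T$.

This model favours the forecaster. The classical model, in which one random forecast is announced per round, is the case where each $\mu_t$ is a point mass. Our lower bounds therefore hold in that model too, and against adaptive adversaries.

Throughout, logarithms are to base 2 and $|\cdot|$ is the Euclidean norm on vectors.

### Previous results

**Upper bounds.** The grid method of Foster and Vohra [1] gives $T_d(\varepsilon)\le(1/\varepsilon)^{O(d)}$ and $\mathrm{Cal}_d(T)=O_d(T^{d/(d+1)})$; see also [2, 3]. Abernethy and Mannor [4] asked whether efficient calibration is possible. Peng [5] proved $T_d(\varepsilon)\le d^{\widetilde O(1/\varepsilon^2)}$, and Fishelson and Mohri [6] improved this to $d^{O(1/\varepsilon)}$.

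**Lower bounds for large d.** Peng [5] proved $T_d(\varepsilon)\ge d^{\widetilde\Omega(\log(1/\varepsilon))}$ for $\varepsilon>2^{-d^{1/3}}$, and left closing the gap as an open problem. Fishelson, Golowich, Mohri and Schneider [7] proved $T_d(\varepsilon)\ge\exp(\Omega(\min\{d^{1/14},\varepsilon^{-1/6}\}))$.

**Lower bounds for fixed d.** For fixed d, those two results concern only bounded horizons. To my knowledge, the best lower bound as $T\to\infty$ was the binary one: $\Omega(T^{0.543})$, due to Dagan et al. [8] following Qiao and Valiant [9]. So a bound of the form $C(d)\,T^{2/3}$, valid for every d, had not been excluded. The stronger lower bounds known for multicalibration [10, 11] use additional group constraints and do not apply here.

### New results

**Theorem 1.** For all $d\ge3$ and $T\ge1$,

$$\mathrm{Cal}_d(T)\ \ge\ \frac{T^{d/(d+2)}}{(2d+\log T)^{11d}} .$$

Consequently, $T_d(\varepsilon)\ge(1/\varepsilon)^{d/2+1-o(1)}$ for fixed d as $\varepsilon\to0$. Moreover, for an absolute constant C,

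$$T_d(\varepsilon)=(1/\varepsilon)^{\Theta(d)}\qquad\text{whenever }\varepsilon\le d^{-Cd}.$$

The optimal error is thus $T^{1-\Theta(1/d)}$. The exponent is new for every $d\ge3$; for three outcomes it is $3/5$.

**Theorem 2.** For all $d\ge2$ and $0<\varepsilon\le1/8$,

$$T_d(\varepsilon)\ \ge\ (d\varepsilon^2/32)^{1/(16\varepsilon)} .$$

Together with [6], this gives, for each fixed $\delta>0$,

$$T_d(\varepsilon)=d^{\Theta(1/\varepsilon)}\qquad\text{whenever }d\ge(8/\varepsilon)^{2+\delta}.$$

For $d\ge4096$, applying Theorem 2 at accuracy $\max\{\varepsilon,8/\sqrt d\}$ also gives $T_d(\varepsilon)\ge\exp(\Omega(\min\{\sqrt d,1/\varepsilon\}))$. This improves both exponents in [7].

The same argument applies to swap regret. A learner that plays distributions $\mu_t$ over actions, and then sees payoff functions $g_t$, has swap regret

$$\sum_x\max_{x'}\sum_t\mu_t(x)\big(g_t(x')-g_t(x)\big).$$

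**Theorem 3.** The following hold in expectation against oblivious adversaries. In (a) and (b), D is a positive integer, $n=512D^2$ and $T\le2^D$.

(a) If forecasts and outcomes lie in the Euclidean unit ball of $\mathbb R^n$, the calibration error in the Euclidean norm is at least $T/(32D)$.

(b) On the action set $\{0,1\}^n$, with linear payoffs taking values in $[-1,1]$, the swap regret is at least $T/(68D)$.

(c) With N actions, payoffs in $[0,1]$ and $\varepsilon\le1/32$, swap regret at most $\varepsilon T$ requires $T\ge(\tfrac12\varepsilon^2\log N)^{1/(64\varepsilon)}$.

These compare with earlier work as follows.

- Part (a) matches the $\exp(O(1/\varepsilon))$ upper bound of [6].
- Part (b) improves the extensive-form lower bound of Daskalakis et al. [12] from $\exp(\Omega(\min\{n^{1/14},\varepsilon^{-1/6}\}))$ to $\exp(\Omega(\min\{\sqrt n,1/\varepsilon\}))$. It also answers their first open question, which asks whether such a bound holds for products of simplices, the strategy sets of Bayesian games.
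- Part (c) matches the $(\log N/\varepsilon)^{O(1/\varepsilon)}$ upper bound of [13, 14] when $\log N\ge(1/\varepsilon)^{2+\delta}$. The lower bound in [13] gives $\exp(\Omega(1/\varepsilon))$ in this range.

### The idea and its sources

Our argument has a parallel in the work of Phade and Anantharam [15] on learning with prospect-theoretic preferences. They observe that calibration *convexifies*. If the set of distributions justifying an action is not convex, pooling phases that each lie in the set can give an average outside it. They turn this into an impossibility theorem, using an oblivious adversary that plays in phases and examining the learner at both ends of a phase.

A similar effect appears in our lower bound for calibration itself. We place the phase means on a non-convex set, a paraboloid. A forecast that pools several phases must lie above the paraboloid, at a height equal to their variance. We examine each forecast at both ends of each phase, at every scale, and show that it cannot use this height without incurring error. Forecasts must therefore track the individual phases, and sampling noise then gives the bound.

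Three ideas are borrowed. Early stopping comes from [9], and random skipping in a tree from the swap regret lower bound of [13]. The sequence in Section 4 is a variant of Peng's [5], with a new analysis. All lower-bound proofs below are self-contained.

## 2. Outcomes may lie inside the simplex

By conditioning on its private randomness, we may assume that the forecaster is deterministic.

Let $p=(p_1,\dots,p_T)$ be a random sequence in $\Delta_d$. Given p, draw vertices $y_t$ independently with means $p_t$. Put $\nu_t=\mathbb E[\mu_t\mid p]$. Then $\nu_t$ depends only on $p_1,\dots,p_{t-1}$. All the $\nu_t$ are supported on one finite set, because there are finitely many outcome histories. Also,

$$\mathbb E[\mu_t(q)(y_t-q)\mid p]=\nu_t(q)(p_t-q).$$

Jensen's inequality gives $\mathbb E\,\mathrm{Cal}(\mu,y)\ge\mathbb E\,\mathrm{Cal}(\nu,p)$.

It therefore suffices to construct a random sequence in $\Delta_d$ on which every deterministic forecaster has large expected error.

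## 3. Proof of Theorem 1

### 3.1 The adversary

Put

$$m=d-2,\qquad L=\max\Big\{2,\Big\lceil\frac{\log T}{d+2}\Big\rceil\Big\},\qquad b=4^L,\qquad \rho=\frac{1-1/L}{2}.$$

Let $R=2^s$ be the power of two with $288(dL)^3\le R<576(dL)^3$, and put

$$\pi=\frac1{8dLR^m}.$$

Note that $1/4\le\rho\le1/2$ and $\rho^L\ge2^{-L}/4$.

**Boxes.** Take a complete binary tree of depth $mL$. For a node v of depth j, put $h_v=\rho^{\lfloor j/m\rfloor}$.

The root has box $[0,1]^m$. The box of an internal node v of depth j has side $h_v$ in coordinate $1+(j\bmod m)$. Delete the open middle slab of width $h_v/L$ in that coordinate, and give the two remaining boxes to the children. Then:

- every side of the box of v is at most $h_v$;
- the box of v is at distance at least $h_v/L$ from every other box of the same depth.

For v of depth j, let $\hat v$ be its ancestor of depth $\max\{0,j-ms\}$.

**Order of play.** Traverse the whole tree depth first. On entering a node v, and again on leaving it, toss an independent coin with heads probability π. Heads *cancels* all leaves below $\hat v$ that have not yet been played. The traversal and the tosses continue regardless of cancellations, and they use up no rounds.

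Between the two tosses at a leaf, *play* that leaf unless it has been cancelled. Playing a leaf takes a sequence of rounds. In each such round t, let $u_t$ be the centre of the leaf's box, and draw an independent uniform sign $\zeta_t$. The play ends when the signs drawn at this leaf sum to $\pm b$.

**Outcomes.** The first $m+1$ coordinates of $p_t$ are

$$\frac1{2d}\big(u_t,\ 1+|u_t|^2+\zeta_t\big).$$

They are nonnegative and sum to at most $(2m+2)/(2d)<1$. The last coordinate takes the remaining mass.

Let Λ be the total number of rounds in the traversal. If $\Lambda\ge T$, use the first T outcomes. Otherwise, set $p_t=e_I$ for $\Lambda<t\le T$, where I is a single independent uniform element of $\{1,\dots,d\}$.

**Lemma 4.** $\mathbb E\min\{\Lambda,T\}\ge T/8$.

*Proof.* A leaf has $mL+1\le dL$ ancestors, counting itself. Each ancestor equals $\hat v$ for at most $2R^m$ nodes v. So at most $4dLR^m$ tosses can cancel the leaf, and it is played with probability at least $1/2$.

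The duration of a play is the exit time of simple random walk from $(-b,b)$, and is independent of the coins. Its mean is $b^2$ and its second moment is $(5b^4-2b^2)/3\le2b^4$.

Put $M=2^{mL}b^2=2^{(d+2)L}\ge T$. Then $\mathbb E\Lambda\ge M/2$, and Minkowski's inequality gives $\mathbb E\Lambda^2\le2M^2$. Since $\min\{x,2M\}\ge x-x^2/(8M)$, we get $\mathbb E\min\{\Lambda,2M\}\ge M/4$. Finally, $\min\{\Lambda,T\}\ge\frac{T}{2M}\min\{\Lambda,2M\}$. ∎

### 3.2 Each forecast incurs error in proportion to its use

Fix $q\in\Delta_d$. Let $w_t\in[0,1]$ be weights that vanish for $t>\min\{\Lambda,T\}$. Assume that $w_t$ is determined by the tosses and signs that precede $\zeta_t$. Put

$$W=\sum_tw_t,\qquad \xi=\sum_tw_t(p_t-q).$$

**Proposition 5.** $\ \mathbb EW\le650\,d^2L^2R^d\,4^L\ \mathbb E\|\xi\|_1$.

*Proof.* Write the first $m+1$ coordinates of q as

$$\frac1{2d}\big(a,\ 1+|a|^2+\gamma\big),\qquad a\in\mathbb R^m,\ \gamma\in\mathbb R .$$

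Then $|a|\le2d$, and γ is the height of q above the paraboloid. Define

$$X=\sum_tw_t(u_t-a),\qquad S=\sum_tw_t|u_t-a|^2,\qquad Z=\sum_tw_t\zeta_t,$$

$$Y=S-\gamma W+Z,\qquad \mathcal E=\mathbb E\big(|X|+|Y|\big).$$

All these sums are bounded, since they have at most T nonzero terms.

We have $X=2d(\xi_1,\dots,\xi_m)$. Expanding the square gives $Y=2d\,\xi_{m+1}-2\langle a,X\rangle$. Hence

$$\mathcal E\le2d(1+4d)\,\mathbb E\|\xi\|_1\le10d^2\,\mathbb E\|\xi\|_1. \tag{1}$$

Since $\mathbb EZ=0$, we also have

$$|\gamma|\,\mathbb EW\le\mathbb ES+\mathcal E. \tag{2}$$

Steps 1 and 2 show that the squared loss S is controlled by the calibration error:

$$\mathbb ES\le R^d\mathcal E. \tag{3}$$

Step 3 deduces the proposition.

**Step 1: split the rounds into at most dL blocks.**

Call a node v *near* if its box is at distance less than $h_v/(2L)$ from a. Each depth has at most one near node, and the parent of a near node is near. So the near nodes form a path from the root, possibly empty.

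Call v a *block* if it is a near leaf, or if it is not near but all its proper ancestors are. The subtrees of the blocks partition the leaves. There are at most $mL+1\le dL$ blocks, and they depend only on q.

For a block v and any point u of its box,

$$|u-a|\le3d\,h_v. \tag{4}$$

If v is the root, this follows from $|a|\le2d$ and $|u|\le\sqrt m$. Otherwise, the parent $v'$ is near and $h_{v'}\le4h_v$, so

$$|u-a|\le(\sqrt m+\tfrac14)h_{v'}\le(4\sqrt m+1)h_v\le3d\,h_v.$$

Let $W_v,X_v,S_v$ be the sums $W,X,S$ restricted to rounds played in the subtree of v. We claim that

$$S_v\le18d^2L\,h_v\,|X_v|. \tag{5}$$

If v is a near leaf with centre u, then $S_v=|u-a|\,|X_v|$, and (4) suffices. If v is not near, projecting a onto its box gives a unit vector ω with $\langle\omega,u-a\rangle\ge h_v/(2L)$ throughout the box. Hence $|X_v|\ge W_vh_v/(2L)$. By (4), $S_v\le9d^2h_v^2W_v$, and (5) follows.

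**Step 2: examine each block at both ends.**

Put

$$U=|\gamma|\,\mathbb EW+R\mathcal E/\pi.$$

We show that every block v satisfies

$$\mathbb ES_v\le144\,d^2L^2\,U/R. \tag{6}$$

Let $r=Rh_v/(2L)$. If $r^2<2\gamma$, then (4) gives

$$S_v\le9d^2h_v^2W\le72d^2L^2\gamma W/R^2,$$

which implies (6). So assume $r^2\ge2\gamma$.

Consider either of the two tosses at v, and let A be the event that it shows heads. *On A, every later round of the traversal has $|u_t-a|\ge r$.* If $\hat v$ is the root, this holds because there are no later rounds. Otherwise, $\hat v$ lies exactly $ms$ levels above v. It is therefore near, and $h_{\hat v}=\rho^{-s}h_v\ge Rh_v$. Later rounds use other boxes of the same depth as $\hat v$. These are not near, so their distance from a is at least $h_{\hat v}/(2L)\ge r$.

It follows that on A every later round satisfies

$$|u_t-a|^2-\gamma\ \ge\ \tfrac12|u_t-a|^2\ \ge\ \tfrac r2|u_t-a|.$$

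Let $X',Y',Z'$ be the sums $X,Y,Z$ restricted to rounds before the toss. Summing the last inequality with weights $w_t$ gives, on A,

$$(Y-Y')-(Z-Z')\ \ge\ \tfrac r2|X-X'|\ \ge\ \tfrac r2\big(|X'|-|X|\big).$$

Rearranging,

$$\mathbf 1_A\big(Y+\tfrac r2|X|\big)\ \ge\ \mathbf 1_A\big(Y'+\tfrac r2|X'|\big)+\mathbf 1_A(Z-Z'). \tag{7}$$

We take expectations in (7), using four facts.

- The left side has expectation at most $R\mathcal E$, because $\max\{1,r/2\}\le R$.
- $\mathbb E[\mathbf 1_A(Z-Z')]=0$, because for each later round both A and $w_t$ are determined before $\zeta_t$ is drawn.
- A has probability π and is independent of $(X',Y')$.
- $\mathbb EY'\ge-|\gamma|\,\mathbb EW$, because $\mathbb EZ'=0$.

Together these give $\mathbb E|X'|\le2U/r$.

Now $X_v$ is the difference between the values of $X'$ at the two tosses. Therefore

$$\mathbb E|X_v|\le\frac{4U}r=\frac{8LU}{Rh_v},$$

and (5) gives (6).

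Sum (6) over the blocks, then use the choice of R and (2):

$$\mathbb ES\le\frac{144(dL)^3}{R}\,U\le\frac U2\le\frac12\Big(\mathbb ES+\mathcal E+\frac{R\mathcal E}{\pi}\Big).$$

Hence $\mathbb ES\le(1+8dLR^{m+1})\mathcal E\le R^{m+2}\mathcal E$. This is (3).

**Step 3: bound the total weight.**

Let $W_*$ be the weight of the rounds played at the near leaf, or zero if there is no near leaf. Every other round has $|u_t-a|\ge\rho^L/(2L)\ge2^{-L}/(8L)$. By (3),

$$\mathbb E(W-W_*)\le64L^24^L\,\mathbb ES\le64L^24^LR^d\mathcal E. \tag{8}$$

Let $J_t$ be the sum of the signs drawn at the near leaf up to round t. Let J be its value at the end of the full traversal. Both are zero if that leaf does not exist or is cancelled. Then $(J_t)$ is a martingale bounded by b, with limit J. So

$$\mathbb E[Jw_t\zeta_t]=\mathbb E[J_tw_t\zeta_t]=\mathbb E\big[w_t\mathbf 1\{\text{round }t\text{ is played at the near leaf}\}\big].$$

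Summing over t gives $\mathbb EW_*=\mathbb E[JZ]\le b\,\mathbb E|Z|$.

From $Z=Y-S+\gamma W$, together with (2) and (3),

$$\mathbb E|Z|\le2(\mathcal E+\mathbb ES)\le4R^d\mathcal E.$$

Combining this with (8), and using $b=4^L$ and $L\ge2$, we get $\mathbb EW\le65L^24^LR^d\mathcal E$. Now apply (1). ∎

### 3.3 Summing over forecasts

Fix a deterministic forecaster ν. For each q, apply Proposition 5 with

$$w_t=\nu_t(q)\,\mathbf 1\{t\le\min\{\Lambda,T\}\}.$$

Call the resulting sums $W_q$ and $\xi_q$. Then $\sum_qW_q=\min\{\Lambda,T\}$.

The padding rounds change the error vector of q from $\xi_q$ to $\xi_q+\lambda(e_I-q)$, for some $\lambda\ge0$. This cannot decrease coordinate I. So the final $\ell_1$ norm is at least $\max\{(\xi_q)_I,0\}$.

The coordinates of $\xi_q$ sum to zero, and I is uniform and independent of $\xi_q$. Hence the expected final norm is at least $\mathbb E\|\xi_q\|_1/(2d)$. Proposition 5 and Lemma 4 now give

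$$\mathbb E\,\mathrm{Cal}(\nu,p)\ \ge\ \frac{T}{10400\,d^3L^2R^d\,4^L}.$$

By the choice of L, we have $4^L\le16T^{2/(d+2)}$ and $6\le dL\le2d+\log T$. Since $dL\ge6$, both $16\cdot10400$ and R are at most $(dL)^7$. The denominator is therefore at most

$$(dL)^{7d+10}\,T^{2/(d+2)}\le(2d+\log T)^{11d}\,T^{2/(d+2)}.$$

This proves the first assertion of Theorem 1.

For the other assertions, let $T=T_d(\varepsilon)$ and $k=\log(1/\varepsilon)\ge1$. If $T\ge\varepsilon^{-d}$, the claimed lower bounds hold. Otherwise $2d+\log T\le3dk$, and the first assertion gives

$$T\ \ge\ \Big(\frac{2^k}{(3dk)^{11d}}\Big)^{(d+2)/2}.$$

For fixed d, the right side is $(1/\varepsilon)^{d/2+1-o(1)}$. If $k\ge Cd\log d$ for a large absolute constant C, then $(3dk)^{11d}\le2^{k/2}$, so $T\ge\varepsilon^{-d/4}$. The matching upper bound is that of [1]. ∎

## 4. Proofs of Theorems 2 and 3

### 4.1 A labelled tree

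Fix integers $K\ge2$ and $D\ge1$, and put

$$B=4KD,\qquad\theta=\frac1{4B},\qquad n=128K^2D^2.$$

Partition $\{1,\dots,n\}$ into groups $G_1,\dots,G_D$, each of size $32KB$.

Take a complete K-ary tree of depth D. Give each node of depth $j\ge1$ an independent uniform label from $G_j$. Number the leaves $1,\dots,K^D$ from left to right. Let $z_t\in\{0,1\}^n$ be the indicator vector of the D labels on the path to leaf t. It has exactly one nonzero entry in each group.

**Lemma 6.** For every fixed $H\subseteq\{1,\dots,n\}$ there is a random vector $f_H$, determined by the labels, such that:

1. its entries lie in $\{-1,0\}$ on H and in $\{0,1\}$ off H;
2. it has at most $8B$ nonzero entries;
3. for every $t\le K^D$,

$$\mathbb E\big[\langle f_H,\ z_t-\theta\mathbf 1\rangle\ \big|\ z_1,\dots,z_{t-1}\big]\ \ge\ \tfrac14 .$$

*Proof.* **Case 1: some group contains more than 8B elements of H.** Let $f_H$ equal $-1$ on exactly $8B$ of these elements and 0 elsewhere. Then $\langle f_H,z_t-\theta\mathbf 1\rangle\ge-1+8B\theta=1$.

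**Case 2: every group contains at most 8B elements of H.** Each label then lies in H with probability at most $1/(4K)$.

Call a non-root node an *exit* if its label is the first one outside H on the path from the root. No exit is an ancestor of another, so the exits are ordered from left to right. Let F be the set of labels of the last B exits, or of all exits if there are fewer than B. Let $f_H$ be the indicator vector of F. Properties 1 and 2 hold, and $\langle f_H,\theta\mathbf 1\rangle\le1/4$.

Condition on $z_1,\dots,z_{t-1}$. The label of leaf t is independent of these vectors. With probability at least $7/8$ it lies outside H, and then the path to leaf t contains an exit v.

Condition also on such a $z_t$. Every exit to the right of v lies in a subtree rooted at a right sibling of a node on this path. There are at most $KD$ such subtrees, and their labels are independent of $z_1,\dots,z_t$.

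A node k levels below the root of such a subtree can be an exit only if its k proper ancestors in that subtree have labels in H. So the conditional expected number of exits to the right of v is at most

$$KD\sum_{k\ge0}K^k(4K)^{-k}=\frac B3.$$

By Markov's inequality, with probability at least $2/3$ there are fewer than B of them. In that event the label of v belongs to F, so $\langle f_H,z_t\rangle\ge1$.

Since $\langle f_H,z_t\rangle\ge0$ always, the expectation in property 3 is at least $\frac78\cdot\frac23-\frac14\ge\frac14$. ∎

### 4.2 Calibration

Fix $x\in\mathbb R^n$ and take $H=\{i:x_i>\theta\}$. Property 1 gives $\langle f_H,\theta\mathbf 1-x\rangle\ge0$.

Let $T\le K^D$, and let $w_t\ge0$ be any weights determined by $z_1,\dots,z_{t-1}$. Property 3 then gives

$$\mathbb E\Big\langle f_H,\ \sum_{t\le T}w_t(z_t-x)\Big\rangle\ \ge\ \frac14\,\mathbb E\sum_{t\le T}w_t. \tag{9}$$

**Proof of Theorem 2.** The bound is trivial if $d\varepsilon^2<32$. Otherwise take

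$$D=\Big\lceil\frac1{4\varepsilon}\Big\rceil-1,\qquad K=\Big\lfloor\sqrt{d\varepsilon^2/8}\Big\rfloor .$$

Then $1/(8\varepsilon)\le D<1/(4\varepsilon)$, $K\ge\max\{2,\sqrt{d\varepsilon^2/32}\}$ and $n\le d$.

Use the outcomes $p_t=z_t/D$, extended by zeros to lie in $\Delta_d$. For each forecast q, apply (9) with $x=D(q_1,\dots,q_n)$ and $w_t=\nu_t(q)$. Since $\|f_H\|_\infty\le1$, summing over q gives

$$\mathbb E\,\mathrm{Cal}(\nu,p)\ge\frac T{4D}>\varepsilon T\qquad\text{for every }T\le K^D.$$

Hence $T_d(\varepsilon)>K^D\ge(d\varepsilon^2/32)^{1/(16\varepsilon)}$.

If $d\ge(8/\varepsilon)^{2+\delta}$, then $d\varepsilon^2/32\ge d^{\delta/(2+\delta)}$. The lower bound is then $d^{\Omega(1/\varepsilon)}$, matching [6]. ∎

**Proof of Theorem 3(a).** Take $K=2$, so that $B=8D$ and $n=512D^2$. Use the unit vectors $z_t/\sqrt D$ as outcomes. For each forecast q, apply (9) with $x=\sqrt D\,q$ and $w_t=\mu_t(q)$. Property 2 gives $|f_H|\le8\sqrt D$. By Cauchy–Schwarz, the total expected error is at least

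$$\frac{T}{4\cdot\sqrt D\cdot8\sqrt D}=\frac T{32D}.\qquad∎$$

### 4.3 Swap regret

Identify a set H with its indicator vector $\mathbf 1_H$. Consider the payoffs

$$g_t(H)=\langle\mathbf 1_H,\ z_t-\theta\mathbf 1\rangle.$$

By property 1, $\mathbf 1_H+f_H$ is again an indicator vector. Swaps are chosen in hindsight, so we may swap each H to this set. Multiply property 3 by $\mu_t(H)$ and sum over t and H. For $T\le K^D$, this shows that the expected gain from these swaps is at least $T/4$. It remains to normalise the payoffs.

**Proof of Theorem 3(b).** Take $K=2$. Then $|g_t|\le D+\theta n=17D$. The linear payoffs $g_t/(17D)$ take values in $[-1,1]$ and force expected swap regret at least $T/(68D)$. ∎

**Proof of Theorem 3(c).** The bound is trivial if $\varepsilon^2\log N<2$. Otherwise take

$$D=\Big\lceil\frac1{16\varepsilon}\Big\rceil-1,\qquad K=\Big\lfloor\sqrt{2\varepsilon^2\log N}\Big\rfloor .$$

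Then $1/(32\varepsilon)\le D<1/(16\varepsilon)$, $K\ge\max\{2,\sqrt{(\varepsilon^2\log N)/2}\}$ and $n\le\log N$.

Use as actions the sets with at most $9B$ elements in each group. There are at most $2^n\le N$ of them, and we add duplicates to obtain exactly N actions. This family is closed under our swaps. Indeed, Case 1 of Lemma 6 only removes elements, and Case 2 adds at most B elements to a set with at most $8B$ per group.

On this family, $-9D/4\le g_t\le D$. So the payoffs $(g_t+3D)/(4D)$ lie in $[0,1]$. They force expected swap regret at least $T/(16D)>\varepsilon T$ for every $T\le K^D$. Finally, $K^D\ge(\tfrac12\varepsilon^2\log N)^{1/(64\varepsilon)}$. ∎

## 5. What remains open

Theorems 1 and 2 determine $\log T_d(\varepsilon)$ up to a constant factor when $\varepsilon\le d^{-Cd}$, and when $\varepsilon\le1/8$ and $d\ge(8/\varepsilon)^{2+\delta}$. They do not determine it between these two ranges. For fixed $d\ge3$, the exact exponent of $1/\varepsilon$ also remains open: it lies between $d/2+1$ and $d+1$.
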